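\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\te}{\theta}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Rough PDEs with general Hamiltonians]{Viscosity solutions of rough PDEs\\ with general nonlinear Hamiltonians}
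\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove comparison, existence and continuity in the driver for the degenerate parabolic equation $du=F(t,\te,u,Du,D^2u)\,dt+\si^l(\te,u,Du)\,dx^l$ with Lipschitz initial data. The driver is a multidimensional geometric rough path of any H\"older regularity, and the smooth Hamiltonians $\si^l$ may be nonlinear in all their arguments. The solution exists until its Lipschitz norm blows up, and it is global under a linear growth condition. We also show that uniqueness can fail for H\"older initial data of any exponent below one, even with a compactly supported Hamiltonian and a scalar Brownian driver.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
du=F(t,\te,u,Du,D^2u)\,dt+\sum_{l=1}^d\si^l(\te,u,Du)\,dx^l_t, & (t,\te)\in(0,T)\times\R^n,\\
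u(0,\te)=\alpha(\te), & \te\in\R^n,
\end{cases}
\end{equation}
where $F$ is degenerate elliptic, the Hamiltonians $\si^l$ are smooth, and $x$ is the first level of a geometric rough path $\bx$.

The known well-posedness results depend on the form of $\si$:
\begin{itemize}
\item Lions and Souganidis treat $\si(Du)$ in \cite{LS98,LS00b} and $\si(u)$ in \cite{LS00a}.

\item Hamiltonians which are affine in $Du$ are covered by \cite{CFO,GTT,BKMZ}. In particular, Gubinelli, Tindel and Torrecilla \cite{GTT} define controlled viscosity solutions for a general $\si$ and a driver of H\"older exponent above $1/3$. Their Theorems 4.7 and 5.5 give existence and uniqueness when $F$ is of first order and $\si^l$ is either $-A_l(\te)\cdot Du$ or $H_l(u)$.

\item For a nonlinear $\si(\te,Du)$ and a single signal, one can handle quadratic Hamiltonians \cite{FGLS}, classes of convex ones \cite{Se1}, and Hamiltonians obeying global structural conditions on their derivatives \cite{So}. The introduction of \cite{FGLS} also reports work of Lions and Souganidis on several Brownian signals under conditions of the last type. For $\si(\te,Du)$ and several rough signals, Seeger \cite{Se2} proves existence assuming a comparison principle, and lists cases where one is available.

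\item For a general $\si(\te,u,Du)$, Buckdahn, Keller, Ma and Zhang \cite{BKMZ} obtain comparison by way of classical solutions. This works on a short interval depending on higher derivatives of the data, or under an extra condition which they verify when $\si$ is affine in $Du$. They leave open a direct proof of the comparison principle.
\end{itemize}

In these works the rough term is removed either by a change of unknown or by testing against smooth solutions of the equation with $F=0$. A global change of unknown requires $\si$ to be affine in $Du$. The second method requires a smooth solution of a doubled equation, classically started from $|\te-\te'|^2/\ep$, and the restrictions on $\si$ serve to control its lifetime as $\ep\to0$.

We obtain the following results, in any dimensions $n,d$ and for any H\"older exponent of $\bx$.
\begin{itemize}
\item Let $\si(\te,u,Du)$ be smooth, with no convexity, commutation or growth condition, and let $\alpha$ be bounded and Lipschitz. Then \eqref{eq:main} has a solution until its Lipschitz norm blows up. This solution satisfies comparison with all bounded semicontinuous sub- and supersolutions (Theorem \ref{thm:local}).

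\item If $\si$ has linear growth in the sense of Hypothesis \ref{hyp:global}, the solution is global and depends continuously on $\bx$. If moreover $\si$ is independent of $u$ or affine in $Du$, then $\alpha$ may be any bounded uniformly continuous function (Theorem \ref{thm:global}). This contains both well-posedness theorems of \cite{GTT}.

\item In general the Lipschitz assumption on $\alpha$ cannot be replaced by a H\"older one. There is a $\si\in C_c^\infty(\R^2)$ such that $du=\si(u,\partial_\te u)\circ dB$ has, almost surely, two bounded uniformly continuous solutions with the same H\"older initial condition (Theorem \ref{thm:nonunique}). So the comparison principle is false in its unrestricted form.
\end{itemize}
The drift $F$ is subject to Lipschitz versions of the usual structure condition of \cite{CIL}, which allow degenerate Isaacs operators. Our notion of solution agrees with that of \cite{GTT} when the H\"older exponent exceeds $1/3$ (Proposition \ref{prop:equiv}).

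Here is the main idea. We regard the value $r$ of the solution as a space variable, and we start the doubled equation from a small perturbation of
\[
\log(r-r')-\tfrac12\log\big(\ka^2+|\te-\te'|^2\big).
\]
We solve it only near one almost maximal point, in coordinates where $r-r'$ and $\te-\te'$ are rescaled. In those coordinates the initial condition has derivatives bounded independently of the scale. So does the doubled Hamiltonian, because its two terms almost cancel. The lifetime is therefore bounded below as $\ka\to0$. The doubled equation is due to Lions and Souganidis, as is the suggestion of changing its initial condition (see \cite{FGLS}). Treating a graph as a level set is also a known device, see for instance \cite{GS}.

Section \ref{sec:flows} collects what we need about rough characteristics. Section \ref{sec:visc} defines viscosity solutions and proves a rough version of the Crandall--Ishii lemma. General Hamiltonians are treated in Section \ref{sec:local}, global solutions in Section \ref{sec:global}, and the counterexample in Section \ref{sec:counter}.

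\smallskip
\noindent\textbf{Notations:} repeated indices are summed. We write $u_t=u(t,\cdot)$, $\delta x_{st}=x_t-x_s$, $\jp p=(1+|p|^2)^{1/2}$ and $\|\alpha\|_{1,\infty}=\|\alpha\|_\infty+\Lip(\alpha)$. The norm $\|f\|_{C^j}$ is the maximum of the supremum norms of $f,\dots,D^jf$. When $x$ is smooth, a \emph{classical} viscosity solution is one in the sense of \cite{CIL}. Constants may depend without mention on $F,\si,T$, the H\"older exponent of $\bx$ and an upper bound for its H\"older norm. They never depend on the initial time, so statements made from time $0$ apply from any later time.

\section{Rough flows and characteristics}\label{sec:flows}

\subsection{Rough flows}
The following assumption is in force throughout.

\begin{hyp}\label{hyp:x}
For some $\gamma\in(0,1/2]$, $\bx$ is a weakly geometric $\gamma$-H\"older rough path over $\R^d$, defined on $[0,T]$. Its second level is denoted by $\bx^{\mathbf 2}$.
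\end{hyp}

By $\bx^k\to\bx$ we mean uniform convergence of all levels with bounded $\gamma$-H\"older norms. Every $\bx$ is such a limit of lifts of smooth paths. Moreover each increment $\bx_{st}$ is the truncated signature of a Lipschitz path of length $O(|t-s|^\gamma)$. We refer to \cite[Chapters 7 and 8]{FV} for these facts, and to \cite[Chapters 10 and 11]{FV} for the next one.

\begin{prop}\label{prop:flow}
Let $V_1,\dots,V_d\in C_b^\infty(\R^m;\R^m)$. The equation $dy=V_l(y)\,dx^l$ generates a flow $(\varphi_{s,t})_{s,t\in[0,T]}$ of smooth diffeomorphisms. For every $j$ we have $\|\varphi_{s,t}-\mathrm{Id}\|_{C^j}\le C|t-s|^\gamma$, where $C$ depends on finitely many derivatives of $V$. If $\bx^k\to\bx$, the flows converge in $C^j$, uniformly in time. If $\gamma>1/3$, then
\begin{equation}\label{eq:euler}
\big\|\varphi_{s,t}-\mathrm{Id}-V_l\,\delta x^l_{st}-(DV_l)V_k\,\bx^{\mathbf 2;kl}_{st}\big\|_{C^j}\le C|t-s|^{3\gamma}.
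\end{equation}
\end{prop}

\subsection{Regular solutions}
Let $\cK^l(\xi,\zeta)$, $1\le l\le d$, be smooth on an open subset of $\R^m\times\R^m$ and positively homogeneous of degree one in $\zeta$. The characteristics of the equation $d\Theta=\cK^l(\xi,D\Theta)\,dx^l$ are the solutions of
\begin{equation}\label{eq:char}
d\xi=-\partial_\zeta\cK^l(\xi,\zeta)\,dx^l,\qquad d\zeta=\partial_\xi\cK^l(\xi,\zeta)\,dx^l .
\end{equation}

\begin{defn}
Let $\Theta$ be defined on a relatively open subset of $[0,T]\times\R^m$, smooth in $\xi$, and jointly continuous together with its $\xi$-derivatives. We call $\Theta$ a regular solution for $\cK$ if, along the characteristic issued from any point $(\xi,D\Theta_s(\xi))$ at time $s$, the value $\Theta_t(\xi_t)$ is constant and $\zeta_t=D\Theta_t(\xi_t)$, as long as $(t,\xi_t)$ stays in the domain.
\end{defn}

This notion is invariant under affine changes of the variable $\xi$. We shall often use the following \emph{tangency property}, which is immediate. If two regular solutions have the same gradient at one point, they share the characteristic through it. Along that characteristic their gradients agree and their difference is constant.

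\begin{lem}\label{lem:regular}
Let $Q\subset\R^m$ be closed and convex, and let $Q^\rho$ be its open $\rho$-neighborhood. Assume that $f$ on $Q^\rho$, and $\cK$ on $\{\xi\in Q^\rho,\ |\zeta-Df(\xi)|<\rho\}$, are smooth with bounded derivatives of each positive order. Given $\eta>0$, there is a $\tau>0$, depending only on $\eta,\rho$ and these bounds, with the following property. For each $s$ there is a regular solution $\Theta$ on $\{|t-s|<\tau\}\times Q^{\rho/4}$ such that
\[
\Theta_s=f,\qquad \|\Theta_t-f\|_{C^2}\le\eta .
\]
It depends smoothly on finite dimensional parameters in $f$, and its derivatives in $\xi$ and in the parameters are $\gamma$-H\"older in $t$. If $\bx^k\to\bx$, then $\Theta^k_t-\Theta_t\to0$ in $C^2$, uniformly in $t$.
\end{lem}

\begin{proof}
Multiply the vector fields in \eqref{eq:char} by a cutoff equal to one on $\{\xi\in Q^{3\rho/4},\ |\zeta-Df(\xi)|<\rho/2\}$, and apply Proposition \ref{prop:flow}. For $\xi\in Q^{\rho/2}$, let $(\xi_t,\zeta_t)$ start from $(\xi,Df(\xi))$ at time $s$. When $\tau$ is small, these trajectories stay where the cutoff equals one, and $\xi\mapsto\xi_t$ is $C^1$-close to the identity. As $Q^{\rho/2}$ is convex, this map is a diffeomorphism onto a set containing $Q^{\rho/4}$.

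Define $\Theta_t(\xi_t)=f(\xi)$. For smooth $x$, the method of characteristics and Euler's identity $\cK=\zeta\cdot\partial_\zeta\cK$ give $(D_\xi\xi_t)^*\zeta_t=Df(\xi)$. This relation passes to the limit in the driver, and it says that $\zeta_t=D\Theta_t(\xi_t)$. The other assertions follow from Proposition \ref{prop:flow} and the inverse function theorem.
\end{proof}

\section{Viscosity solutions and test functions}\label{sec:visc}

\subsection{Definition}
From now on the coefficients satisfy the following conditions.

\begin{hyp}\label{hyp:coef}
The function $\si(\te,r,p)$ is smooth. It is bounded, as is each of its derivatives, on sets where $(r,p)$ is bounded. The function $F(t,\te,r,p,M)$ is continuous, nondecreasing in the symmetric matrix $M$, and bounded on sets where $(r,p,M)$ is bounded.
\end{hyp}

Write $X=(\te,r)\in\R^{n+1}$. A vector $\pi\in\R^{n+1}$ with last coordinate $q\ne0$ can be written $\pi=q(-p,1)$. Let $\iota_pa=(a,p\cdot a)$ for $a\in\R^n$, so that $\pi\cdot\iota_pa=0$. For a symmetric matrix $A$ of size $n+1$, set
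\[
\cH^l(X,\pi)=-q\,\si^l(\te,r,p),\qquad
\cF(t,X,\pi,A)=q\,F\big(t,\te,r,p,-q^{-1}\iota_p^*A\,\iota_p\big).
\]
Then $\cH$ is odd and homogeneous of degree one in $\pi$. For either sign of $q$, $\cF$ is nonincreasing in $A$.

\begin{defn}\label{def:visc}
A bounded upper semicontinuous function $u$ on $[0,T_1)\times\R^n$ is a subsolution if the following holds. Let $\Theta$ be a regular solution for $\cH$ with $\partial_r\Theta>0$, and let $g$ be a $C^1$ function of time. If the restriction of $\Theta-g$ to $\{r\le u_t(\te)\}$ has a local maximum at $(t_0,X_0)$ with $t_0>0$, then
\begin{equation}\label{eq:visc}
g'(t_0)\le\cF\big(t_0,X_0,D\Theta_{t_0}(X_0),D^2\Theta_{t_0}(X_0)\big).
\end{equation}
A bounded lower semicontinuous $u$ is a supersolution if the same holds with $\partial_r\Theta<0$ and the set $\{r\ge u_t(\te)\}$. A solution of \eqref{eq:main} on $[0,T^*)$ is a function with $u_0=\alpha$ which is both a sub- and a supersolution on $[0,T_1)$ for every $T_1<T^*$.
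\end{defn}

To read this in the usual way, normalize $g(t_0)=\Theta_{t_0}(X_0)$, and define a test function $\psi$ and its drift $\dot\psi$ by
\begin{equation}\label{eq:psi}
\Theta_t(\te,\psi_t(\te))=g(t),\qquad \dot\psi=g'/\partial_r\Theta .
\end{equation}
The subsolution property says that $\dot\psi\le F(t_0,\te_0,\psi,D\psi,D^2\psi)$ when $\psi$ touches $u$ from above. For smooth $x$ we have $\partial_t\psi=\dot\psi+\si^l(\te,\psi,D\psi)\,dx^l/dt$. Hence bounded classical viscosity sub- and supersolutions satisfy Definition \ref{def:visc}. Every statement about subsolutions below has a symmetric version for supersolutions, with the same proof.

\subsection{Controlled test functions}
In this subsection $\gamma>1/3$, and $\si[\psi]$ stands for $\si(\cdot,\psi,D\psi)$. The class $\cT_\si$ of \cite[Definition 3.4]{GTT} consists of the paths $\psi:[0,T]\to C_b^2(\R^n)$ such that
\begin{equation}\label{eq:ctrl}
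\psi_t-\psi_s=\psi^l_s\,\delta x^l_{st}+\psi^{lk}_s\,\bx^{\mathbf 2;kl}_{st}+\int_s^t\dot\psi_{t'}\,dt'+O(|t-s|^{3\gamma'}),
\end{equation}
where $\gamma'\in(1/3,\gamma]$ and
\[
\psi^l=\si^l[\psi],\qquad \psi^{lk}=\partial_r\si^l[\psi]\,\psi^k+\partial_p\si^l[\psi]\cdot D\psi^k .
\]
One also asks that $\dot\psi$ be continuous, that $\psi^{lk}$ be $\gamma'$-H\"older, and that $\psi^l_t-\psi^l_s=\psi^{lk}_s\delta x^k_{st}+O(|t-s|^{2\gamma'})$. All these paths and remainders take values in $C_b^2$.

A \emph{controlled subsolution} is a function $u$ such that $\dot\psi\le F(t_0,\te_0,\psi,D\psi,D^2\psi)$ at $(t_0,\te_0)$ whenever $\psi\in\cT_\si$ touches $u$ locally from above there. This is \cite[Definition 3.6]{GTT}, with a second order $F$ and with the inequality imposed at interior times. See \cite{BKMZ} for a related equivalence with jets.

\begin{prop}\label{prop:equiv}
A bounded upper semicontinuous function is a controlled subsolution if and only if it is a subsolution in the sense of Definition \ref{def:visc}.
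\end{prop}

\begin{proof}
For $\phi\in C_b^\infty(\R^n)$, take the regular solution equal to $r-\phi(\te)$ at time $s$. Its zero level set at time $t$ is the graph of a function $\cU_{s,t}\phi$. By Lemma \ref{lem:regular}, this function is defined for small $|t-s|$, uniformly over bounded sets of $\phi$. By homogeneity, a level set of a regular solution moves along the characteristics issued from its own normals. Thus $\cU$ has the flow property.

\smallskip
\noindent\emph{Step 1: the functions \eqref{eq:psi} are locally restrictions of elements of $\cT_\si$.}
Replace $\bx$ between $s$ and $t$ by a Lipschitz path of length $O(|t-s|^\gamma)$ with the same first two levels. By \eqref{eq:euler}, this changes $\cU_{s,t}\phi$ by $O(|t-s|^{3\gamma})$ in every $C^j$. For the Lipschitz driver, the equation $d\Phi=\si^l[\Phi]\,dx^l$ holds classically, and iterating it twice gives \eqref{eq:ctrl} with zero drift. By the flow property, $t\mapsto\cU_{s,t}\phi$ therefore satisfies \eqref{eq:ctrl} with zero drift in every $C^j$.

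Next let $\phi^c$ depend smoothly on a finite dimensional parameter, and let $c(t)$ be $C^1$. Then $\cU_{s,t}\phi^{c(t)}$ satisfies \eqref{eq:ctrl} with drift $\partial_c(\cU_{s,t}\phi^c)\cdot c'(t)$. Indeed $\partial_c(\cU_{s,t}\phi^c)$ is $\gamma$-H\"older in $t$, and $1+\gamma\ge3\gamma$. The other requirements for $\cT_\si$ follow from the chain rule.

Now let $\psi$ be given by \eqref{eq:psi}. Near $X_0$, the set $\{\Theta_{t_0}=c\}$ is the graph of a function $\phi^c$, which we cut off so that it lies in $C_b^\infty$. Near $(t_0,\te_0)$ we have $\psi_t=\cU_{t_0,t}(\chi(t)\phi^{g(t)})$, with the drift in \eqref{eq:psi}. Here $\chi$ is a cutoff with small support, equal to one near $t_0$.

It remains to extend this path to $[0,T]$. There is a $\tau_0>0$ such that all the functions $\cU_{s,t}0$ with $|t-s|\le\tau_0$ lie in a fixed bounded set of $C_b^\infty$. At a time $t_1$ just after the support of $\chi$, our path is in this set. Continue it by $\cU_{t_1,t}(\chi_1(t)\psi_{t_1})$, where $\chi_1$ equals one near $t_1$ and zero near $t_1+\tau_1$, for a fixed small $\tau_1\le\tau_0$. The path ends in the same bounded set, so finitely many such steps reach $T$. We proceed in the same way before $t_0$. Hence a controlled subsolution satisfies \eqref{eq:visc}.

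\smallskip
\noindent\emph{Step 2: the converse.}
Let $u$ satisfy Definition \ref{def:visc}, and let $\psi\in\cT_\si$ touch it from above at $(t_0,\te_0)$. We take $\te_0=0$ and set $a=\dot\psi_{t_0}(0)$. Let $\phi\in C_b^\infty$ be equal near $0$ to $\ep|\te|^2$ plus the second order Taylor polynomial of $\psi_{t_0}$. Put $e_t=\psi_t-\cU_{t_0,t}\phi$, and let $e^l,e^{lk}$ be the coefficients of its expansion at time $t_0$. With $B^l=\partial_p\si^l[\phi](0)$, we have
\begin{gather*}
e_{t_0}(\te)=-\ep|\te|^2+o(|\te|^2),\qquad e^l(\te)=B^l\cdot De_{t_0}(\te)+O(|\te|^2),\\
e^{lk}(\te)=-2\ep B^l\cdot B^k+O(|\te|).
\end{gather*}
Since $e^l$ is $C^2$, both $e^l$ and $B^l\cdot De_{t_0}$ equal $-2\ep B^l\cdot\te+O(|\te|^2)$.

Set $h=|t-t_0|$ and $y=B^l\delta x^l_{t_0t}$. Integration along a segment gives
\[
e_{t_0}(\te+y)-e_{t_0}(\te)=-2\ep\,y\cdot\te-\ep|y|^2+O(h^\gamma|\te|^2+h^{3\gamma}).
\]
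The sum $e^l\delta x^l_{t_0t}+e^{lk}\bx^{\mathbf 2;kl}_{t_0t}$ has the same expansion, because the symmetric part of $\bx^{\mathbf 2}$ is $\frac12\delta x\otimes\delta x$. We also have $|\te|^2\le2|\te+y|^2+O(h^{2\gamma})$. Hence, uniformly for small $\te$,
\[
e_t(\te)\le e_{t_0}(\te+y)+Ch^\gamma|\te+y|^2+a(t-t_0)+o(h)\le a(t-t_0)+o(h).
\]
Let $\Theta$ be the regular solution equal to $r-\phi(\te)$ at time $t_0$. Since $\partial_r\Theta_t\to1$ uniformly as $t\to t_0$, we get $\Theta_t(\te,\psi_t(\te))\le a(t-t_0)+o(h)$. The right side is bounded above by a $C^1$ function $g$ with $g(t_0)=0$ and $g'(t_0)=a$. Then \eqref{eq:visc} yields $a\le F(t_0,0,\psi,D\psi,D^2\psi+2\ep I)$, and we let $\ep\to0$.
\end{proof}

\subsection{First properties}
We return to an arbitrary $\gamma$.

\begin{lem}\label{lem:stab}
Let $\bx^k\to\bx$, and let $u^k$ be uniformly bounded continuous subsolutions driven by $\bx^k$. If $u^k\to u$ locally uniformly, then $u$ is a subsolution driven by $\bx$.
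\end{lem}

\begin{proof}
Let $\Theta,g,t_0,X_0$ be as in Definition \ref{def:visc}. Let $\tilde\Theta$ and $\tilde\Theta^k$ be the regular solutions driven by $\bx$ and $\bx^k$ which equal $\Theta_{t_0}-\ep|X-X_0|^2$ at time $t_0$. For $t$ near $t_0$, the function $\Theta_t-\tilde\Theta_t$ is convex on a small ball around $X_0$. By tangency it has a critical point there with value zero, so it is nonnegative.

Therefore $\tilde\Theta-g-(t-t_0)^2$ has a strict local maximum on $\{r\le u\}$ at $(t_0,X_0)$. It follows that $\tilde\Theta^k-g-(t-t_0)^2$ has local maxima on $\{r\le u^k\}$ at points converging to $(t_0,X_0)$. Write \eqref{eq:visc} at these points, then let $k\to\infty$ and $\ep\to0$.
\end{proof}

We shall use the maximum principle in the following form. Let $Z$ be a bounded, relatively closed subset of $[s,t_1)\times\R^m$, let $\Gamma\subset Z$, and let $\Psi$ be bounded and continuous on $Z$. Suppose, for some $C\ge0$, that $g'(t_0)\le C$ whenever $g$ is $C^1$ and $\Psi-g$ attains its maximum over $Z$ at a point of $Z\setminus\Gamma$ with time $t_0$. Then
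\begin{equation}\label{eq:mp}
\sup_Z\Psi\le\sup_\Gamma\Psi+C(t_1-s).
\end{equation}
To see this, take $g(t)=C(t-s)+\ep/(t_1-t)$ and let $\ep\to0$.

\begin{lem}\label{lem:nojump}
For $B\ge1$ and $\ep\in(0,1]$ there is an $h>0$ such that every subsolution with $|u|\le B$ satisfies
\[
u_t(\te_0)\le\sup_{|\te-\te_0|\le\ep}u_s(\te)+\ep\qquad\text{for } 0\le t-s<h,\ \te_0\in\R^n .
\]
\end{lem}

\begin{proof}
Let $Q=\{|\te-\te_0|\le\ep,\ |r|\le B+1\}$. Apply Lemma \ref{lem:regular} at time $s$, with $\eta=\ep/2$ and $f=r-(2B+1)|\te-\te_0|^2/\ep^2$. On $Q$ we have $\partial_r\Theta\ge1/2$ and $\cF(\cdot,D\Theta,D^2\Theta)\le C$, where $C$ depends on $B,\ep$.

Use \eqref{eq:mp} on $Z=\{s\le t<s+h,\ X\in Q,\ r\le u_t(\te)\}$, with $\Gamma$ the part where $t=s$ or $X\in\partial Q$. At points of $Z$ with $X\in\partial Q$ we have $\Theta\le-B$. Hence $u_t(\te_0)-\ep/2\le\sup_{|\te-\te_0|\le\ep}u_s+Ch$, and we take $h$ small.
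\end{proof}

\subsection{A theorem on sums}
The doubled Hamiltonians are $\cH^l(X,\pi)+\cH^l(X',\pi')$. Their regular solutions are rough in time and do not separate variables, so the Crandall--Ishii lemma does not apply directly. Following an idea of \cite{LS00b}, we first take sup-convolutions whose kernels are themselves regular solutions.

We recall \cite[Theorem 8.3]{CIL}. Let $U^1,U^2$ be upper semicontinuous, $\varphi\in C^2$ and $g\in C^1$. Assume that $U^1(t,y^1)+U^2(t,y^2)-\varphi(y^1,y^2)-g(t)$ has an interior local maximum. Assume also that near this point the time components of the parabolic superjets of $U^i$ are bounded above whenever $U^i$ and the other components are bounded. Then, for each $\ep>0$, the closed superjets at the maximum contain elements $(a^i,D_{y^i}\varphi,N^i)$ with
\begin{equation}\label{eq:CI}
a^1+a^2=g',\qquad \operatorname{diag}(N^1,N^2)\le D^2\varphi+\ep I .
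\end{equation}

\begin{prop}\label{prop:sums}
Let $u$ be a subsolution, $v$ a supersolution, $\Psi$ a regular solution for the doubled Hamiltonians, and $g\in C^1$. Assume that the restriction of $\Psi-g$ to $\{r\le u_t(\te),\ r'\ge v_t(\te')\}$ has a local maximum at $(t_0,X_0,X_0')$ with $t_0>0$. Assume also that at this point
\[
D_X\Psi=q(-p,1),\qquad D_{X'}\Psi=-q'(-p',1),\qquad q,q'>0 .
\]
Then for every $\ep>0$ there are symmetric matrices $M,M'$ such that
\begin{gather}
g'(t_0)\le qF(t_0,X_0,p,M)-q'F(t_0,X_0',p',M'),\label{eq:sum1}\\
q\,Ma\cdot a-q'M'b\cdot b\le-D^2\Psi\,(\iota_pa,\iota_{p'}b)\cdot(\iota_pa,\iota_{p'}b)+\ep(|a|^2+|b|^2)\label{eq:sum2}
\end{gather}
for all $a,b\in\R^n$.
\end{prop}

\begin{proof}
Translate each of the two space variables so that $X_0=X_0'=0$, and normalize $\Psi_{t_0}(0,0)=g(t_0)=0$. Let $(\pi^1,\pi^2)$ and $A$ be the gradient and Hessian of $\Psi_{t_0}$ at the origin. Denote the hypograph of $u_t$ by $E^1_t$ and the epigraph of $v_t$ by $E^2_t$.

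\smallskip
\noindent\emph{Step 1: convolution.}
Fix $\nu>|A|$. For $y$ near $0$, let $G^i_t(X;y)$ be the regular solution for $\cH$ with
\[
G^i_{t_0}(X;y)=\pi^i\cdot X-\tfrac\nu2|X-y|^2 .
\]
Choose a small closed ball $Q$ centered at $0$, and then restrict $(t,y^1,y^2)$ to a small neighborhood of $(t_0,0,0)$. We can arrange that $\partial_rG^1>0>\partial_rG^2$ on $Q$, and that $\Psi_t\le g(t)$ on $(E^1_t\cap Q)\times(E^2_t\cap Q)$. We can also arrange that
\begin{equation}\label{eq:concave}
(X,X')\longmapsto G^1_t(X;y^1)+G^2_t(X';y^2)-\Psi_t(X,X')
\end{equation}
is uniformly concave on $Q\times Q$, with an interior critical point.

Both $G^1+G^2$ and $\Psi$ are regular solutions for the doubled Hamiltonians. By tangency, the maximum $\varphi(y^1,y^2)$ of \eqref{eq:concave} does not depend on $t$. Computing it at time $t_0$, we see that $\varphi$ is smooth and that
\[
\varphi(0)=0,\qquad D^2\varphi(0)=-A(I+A/\nu)^{-1}.
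\]
Define the upper semicontinuous functions $U^i(t,y)=\sup\{G^i_t(X;y):X\in E^i_t\cap Q\}$. Then
\begin{equation}\label{eq:UU}
U^1(t,y^1)+U^2(t,y^2)\le\varphi(y^1,y^2)+g(t).
\end{equation}

At $(t_0,0,0)$ the function \eqref{eq:concave} is negative away from the origin. Thus $G^1_{t_0}(X;0)<\Psi_{t_0}(X,0)\le0$ for $X\in E^1_{t_0}\cap Q$, $X\neq0$, and similarly for $G^2$. So $U^i(t_0,0)=0$, and $X=0$ is the only maximizer. By compactness, maximizers tend to $0$ when $(t,y,U^i(t,y))\to(t_0,0,0)$.

Consequently there is a $c>0$ such that maximizers are interior to $Q$ when $U^i>-c$ and $(t,y)$ is near $(t_0,0)$. Replace $U^i$ by $\max(U^i,-c)$. By upper semicontinuity, \eqref{eq:UU} remains true in a smaller neighborhood.

\smallskip
\noindent\emph{Step 2: the superjets of $U^i$.}
We drop the index $i$. Let $(a,\varpi,N)$ be a parabolic superjet of $U$ at $(\bar t,\bar y)$. If $U(\bar t,\bar y)=-c$, this point is a minimum and $a=0$. Otherwise let $\bar X$ be a maximizer. We claim that
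\begin{equation}\label{eq:jet}
a\le\cF\big(\bar t,\bar X,D_XG,(D_X+D_y)^2G-N\big),
\end{equation}
with the derivatives evaluated at $(\bar t,\bar X;\bar y)$.

Given $\ep'>0$, choose a quadratic polynomial $P$ with Hessian $N+\ep'I$, and a $C^1$ function $g_1$ with $g_1'(\bar t)=a$, such that $U-P-g_1$ has a local maximum equal to zero at $(\bar t,\bar y)$. The function $G_{\bar t}(\bar X;\cdot)$ touches $U(\bar t,\cdot)$ from below at $\bar y$. Hence $D_yG=DP$ and $D_y^2G\le N<D^2P$ there.

For $X$ near $\bar X$, the function $G_{\bar t}(X;\cdot)-P$ therefore has a nondegenerate local maximum at a point $y(X)$ near $\bar y$. Call its value $\Theta_{\bar t}(X)$, and extend this smooth function to a regular solution $\Theta$. We have $D\Theta_{\bar t}(X)=D_XG_{\bar t}(X;y(X))$. Every point $(t,Y)$ near $(\bar t,\bar X)$ lies on the characteristic of $\Theta$ through some $(\bar t,X)$ with $X$ near $\bar X$. If $Y\in E_t$, tangency gives
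\[
\Theta_t(Y)=G_t(Y;y(X))-P(y(X))\le U(t,y(X))-P(y(X))\le g_1(t),
\]
with equality at $(\bar t,\bar X)$. So \eqref{eq:visc} applies to $\Theta$ and $g_1$.

Moreover $\Theta_{\bar t}(\bar X+z)\ge G_{\bar t}(\bar X+z;\bar y+z)-P(\bar y+z)$ for small $z$, with equality at $z=0$. Thus $D^2\Theta\ge(D_X+D_y)^2G-N-\ep'I$. Since $\cF$ is nonincreasing in its matrix argument, \eqref{eq:jet} follows as $\ep'\to0$.

\smallskip
\noindent\emph{Step 3: conclusion.}
By Step 2, the Crandall--Ishii lemma applies to \eqref{eq:UU} at $(t_0,0,0)$ and provides $a^i,N^i$ satisfying \eqref{eq:CI}. We pass to the limit in \eqref{eq:jet} along the sequences defining the closed superjets. The maximizers tend to $0$ and $(D_X+D_y)^2G^i_{t_0}=0$, so $a^i\le\cF(t_0,0,\pi^i,-N^i)$. Set
\[
M=\iota_p^*N^1\iota_p/q,\qquad M'=-\iota_{p'}^*N^2\iota_{p'}/q'.
\]
Adding the two inequalities gives \eqref{eq:sum1}. Inequality \eqref{eq:sum2} holds if $\nu$ is large and the parameter in \eqref{eq:CI} is small.
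\end{proof}

\section{Equation with general Hamiltonians}\label{sec:local}

\subsection{The structure condition}
Fix $\Lambda$ to be one of the intervals $[1/2,1]$ or $[1,2]$. If $\si$ does not depend on $r$, take $\Lambda=\{1\}$ instead.

\begin{defn}\label{def:structure}
Let $K,\mu\ge1$. Two jets $(\te,r,p,M)$, $(\te',r',p',M')$ and two numbers $\la\in\Lambda$, $\om\in(0,K]$ form a $(K,\mu)$-configuration if $-K\le r'\le r\le K$, $|p|\le K\mu$, and
\begin{gather}
\mu|\te-\te'|+|r-r'|+|p-\la p'|+|1-\la|\le K\om,\label{eq:conf1}\\
Ma\cdot a-\la M'b\cdot b\le K\Big(\frac{\mu^2}{\om}|a-b|^2+\om|b|^2\Big)\quad\text{for all }a,b\in\R^n.\label{eq:conf2}
\end{gather}
Consider the requirement that for every $K$ there be a constant $C_K$ such that, for all $t$,
\begin{equation}\label{eq:structure}
F(t,\te,r,p,M)-\la F(t,\te',r',p',M')\le C_K\,\om .
\end{equation}
We say that $F$ satisfies \emph{(F1)} if this holds for all $(K,1)$-configurations, \emph{(F2)} if it holds for all $(K,\jp p)$-configurations, and \emph{(F3)} if it holds for all $(K,\mu)$-configurations with $\mu\ge1$.
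\end{defn}

After a change of $K$, (F3) implies (F2) and (F2) implies (F1). To check these conditions, apply \eqref{eq:conf2} to the columns of two matrices $A,A'$. With the Hilbert--Schmidt norm, this gives
\begin{equation}\label{eq:trace}
\tr(AA^*M)-\la\tr(A'A'^*M')\le K\Big(\frac{\mu^2}{\om}|A-A'|^2+\om|A'|^2\Big).
\end{equation}
Thus (F1) holds for $F=\inf_i\sup_j\{\tr(A_{ij}A_{ij}^*M)+b_{ij}\}$ whenever the functions $A_{ij},b_{ij}$ of $(t,\te,r,p)$ are bounded and Lipschitz in $(\te,r,p)$ on sets where $(r,p)$ is bounded, uniformly in $t,i,j$.

\subsection{The doubling estimate}
Let $u$ be a subsolution and $v$ a supersolution on $[0,T_1)$, with $|u|,|v|\le B$ and $B\ge1$. For $\ka\ge0$ put $\ell_\ka(z)=(\ka^2+|z|^2)^{1/2}$, and define
\[
N_\ka(t)=\inf\big\{N\ge0:\ u_t(\te)-v_t(\te')\le N\ell_\ka(\te-\te')\text{ for all }\te,\te'\big\}\in[0,\infty].
\]
This quantity measures the distance between $u$ and $v$ and their Lipschitz regularity at the same time. The following lemma is the main step of the paper.

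\begin{lem}\label{lem:key}
Assume \emph{(F1)} and let $\bar m<\infty$. There is a $\tau>0$, depending on $B$ and $\bar m$ but not on $\ka\ge0$, with the following property. If $t_1\le\min(\tau,T_1)$ and $m:=\sup_{t<t_1}N_\ka(t)\le\bar m$, then $m\le2\max(N_\ka(0),1)$.
\end{lem}

\begin{proof}
We may assume that $m\ge2$.

\smallskip
\noindent\emph{Step 1: coordinates.}
Set $\rho=1/(100(B+1))$ and $\eta=\rho^2/27$. For $|r'|\le B+1$, let
\[
k(r')=-\frac1{100}\log\Big(2\pm\frac{r'}{B+1}\Big),
\]
with the sign chosen so that $k'>0$ if $\Lambda=[1/2,1]$ and $k'<0$ if $\Lambda=[1,2]$. Then
\begin{equation}\label{eq:k}
-\tfrac1{50}\le k\le0,\qquad k''=100\,(k')^2,\qquad 3\eta\le(k')^2\le|k'|\le\rho .
\end{equation}
This convex weight plays the role of the change of unknown in Bernstein's method, cf.\ \cite{Ba,LS00a}. Define
\begin{gather*}
f(X,X')=\log(r-r')-\log\ell_\ka(\te-\te')+k(r'),\\
Z=\{(t,X,X'):\ 0\le t<t_1,\ v_t(\te')\le r'<r\le u_t(\te)\}.
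\end{gather*}
On $Z$ we have $|r|,|r'|\le B$ and $0<r-r'\le m\ell_\ka(\te-\te')$. So $\bar f=\sup_Zf$ satisfies $\log m-1/50\le\bar f\le\log m$.

Pick $(t_*,X_*,X_*')\in Z$ at which $f\ge\bar f-\eta/100$, and put
\[
z_*=\te_*-\te_*',\qquad \ell=\ell_\ka(z_*),\qquad \om=r_*-r_*',\qquad \mu=\om/\ell .
\]
Then $1\le m/2\le\mu\le m$ and $\ell\le\om\le2B$. We use the affine coordinates
\[
\xi_1=\frac{\te-\te'-z_*}{\ell},\qquad \xi_2=\frac{r-r'}{\om}-1,\qquad \xi_3=\te'-\te_*',\qquad \xi_4=r'-r_*' .
\]
In these coordinates
\[
f=\log\mu+\log(1+\xi_2)-\log\ell_{\ka/\ell}(z_*/\ell+\xi_1)+k(r_*'+\xi_4).
\]
Since $\ell_{\ka/\ell}(z_*/\ell)=1$, the derivatives of $f$ of each positive order are bounded on $\{|\xi|\le1/2\}$, independently of $\ka$, of $m$ and of the chosen point. Let $Q=\{|\xi|\le1/4\}$.

If $\si$ does not depend on $r$, we take $k=0$ and omit the coordinate $\xi_4$. The doubled Hamiltonians are then independent of $\xi_4$, so the dual variable $\zeta_4$ remains zero along characteristics. In that case all the terms below containing $k$ or a fourth component are absent.

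\smallskip
\noindent\emph{Step 2: the rescaled Hamiltonians.}
The momenta $\zeta$ dual to $\xi$ are related to $(\pi,\pi')$ by
\begin{equation}\label{eq:momenta}
\pi=(\zeta_1/\ell,\ \zeta_2/\om),\qquad \pi'=(\zeta_3,\zeta_4)-\pi .
\end{equation}
We drop the index $l$. As $\cH$ is odd, the doubled Hamiltonian is
\[
\cK(\xi,\zeta)=\cH(X,\pi)-\cH\big(X',\pi-(\zeta_3,\zeta_4)\big).
\]
We have $\partial_X\cH=-q(\partial_\te\si,\partial_r\si)$ and $\partial_\pi\cH=(\partial_p\si,\ p\cdot\partial_p\si-\si)$. Integrating along the segment which joins the two arguments, we find
\begin{multline}\label{eq:K}
\cK=\int_0^1\Big[-e_\nu\Big(\frac{z_*}{\ell}+\xi_1\Big)\cdot\frac{\partial_\te\si}{\mu}-e_\nu(1+\xi_2)\,\partial_r\si\\
+\zeta_3\cdot\partial_p\si+\zeta_4\,(p\cdot\partial_p\si-\si)\Big](X_\nu,\mu\tilde p_\nu)\,d\nu,
\end{multline}
where
\[
X_\nu=X-\nu(X-X'),\qquad e_\nu=\zeta_2-\nu\om\zeta_4,\qquad \tilde p_\nu=-\frac{\zeta_1-\nu\ell\zeta_3}{e_\nu}.
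\]
On the set $\{\xi\in Q^\rho,\ |\zeta-Df(\xi)|<\rho\}$ we have
\begin{equation}\label{eq:ptilde}
\tfrac12\le e_\nu\le3,\qquad|\tilde p_\nu|\le6,\qquad\text{and}\quad|\tilde p_\nu|\ge\tfrac16\ \text{ if }\ka=0 .
\end{equation}
On this set the functions $X_\nu,e_\nu,\tilde p_\nu$ have derivatives bounded in terms of $B$. Since $|z_*|\le\ell$ and $1\le\mu\le\bar m$, formula \eqref{eq:K} bounds each derivative of $\cK$ in terms of $B$ and $\bar m$ only.

Lemma \ref{lem:regular} now provides $\tau=\tau(B,\bar m)$ and a regular solution $\Psi$, defined near $Q$ for $0\le t<\tau$, such that
\begin{equation}\label{eq:close}
\big\|\Psi_t-(f-\eta|\xi|^2)\big\|_{C^2(Q)}\le\eta/100 .
\end{equation}
In particular $\|\Psi_t-f\|_{C^2(Q)}\le3\eta$, derivatives being taken in $\xi$.

\smallskip
\noindent\emph{Step 3: interior maxima.}
Suppose that the restriction of $\Psi-g$ to $Z$ has a local maximum at a point with $t_0>0$ and $|\xi|<1/4$. We claim that $g'(t_0)\le C$, with $C$ depending on $B$ and $\bar m$.

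At this point $\zeta=D_\xi\Psi$ satisfies
\begin{equation}\label{eq:zeta}
|\zeta_1|\le\tfrac32,\qquad \tfrac34\le\zeta_2\le\tfrac32,\qquad|\zeta_3|\le3\eta,\qquad|\zeta_4-k'|\le|k'| .
\end{equation}
If $\ka=0$, we also have $|\zeta_1|\ge3/4$. Use the notation of Proposition \ref{prop:sums}, and put $\la=q'/q$. By \eqref{eq:momenta},
\begin{equation}\label{eq:qp}
q=\frac{\zeta_2}{\om},\qquad p=-\mu\frac{\zeta_1}{\zeta_2},\qquad \la p'-p=\om\frac{\zeta_3}{\zeta_2},\qquad 1-\la=\om\frac{\zeta_4}{\zeta_2}.
\end{equation}
Hence $|p|\le2\mu$, $|p-\la p'|\le\om$ and $|1-\la|\le\min(\om,1/2)$. Our choice of the sign of $k'$ gives $\la\in\Lambda$. Moreover $\mu|\te-\te'|$ and $r-r'$ are at most $5\om/4$. Thus \eqref{eq:conf1} holds with $K=5$.

Given $a,b\in\R^n$, let $h$ be the vector $(\iota_pa,\iota_{p'}b)$ written in the coordinates $\xi$. Then $h_1=(a-b)/\ell$, $h_3=b$ and $\zeta\cdot h=0$. The last relation and \eqref{eq:zeta} give $|h_2|\le2|h_1|+|h_3|+3|k'h_4|$, so that
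\begin{equation}\label{eq:h2}
h_2^2\le12|h_1|^2+3|h_3|^2+27(k')^2h_4^2 .
\end{equation}
On $Q$ we have $-D^2f\,h\cdot h\le\frac{16}9(|h_1|^2+h_2^2)-k''h_4^2$. Apply Proposition \ref{prop:sums}, with $\ep$ so small that $\ep(|a|^2+|b|^2)\le\eta(|h_1|^2+|h_3|^2)$ for all $a,b$. By \eqref{eq:k}, \eqref{eq:close} and \eqref{eq:h2},
\begin{align*}
q\,(Ma\cdot a-\la M'b\cdot b)&\le2\big(|h_1|^2+h_2^2+|h_3|^2\big)-99(k')^2h_4^2\\
&\le26\big(\ell^{-2}|a-b|^2+|b|^2\big).
\end{align*}
Since $1/q\le4\om/3$ and $\om/\ell^2=\mu^2/\om$, this gives \eqref{eq:conf2} with $K=35$.

We have obtained a $(K,\mu)$-configuration with $K=35+2B$. It is also a $(K\bar m^2,1)$-configuration. By \eqref{eq:sum1} and (F1), $g'(t_0)\le C_{K\bar m^2}\,q\om\le\frac32C_{K\bar m^2}$, as claimed.

\smallskip
\noindent\emph{Step 4: conclusion.}
Reduce $\tau$ so that $C\tau\le\eta/100$. Apply \eqref{eq:mp} to $Z\cap\{\xi\in Q\}$, which is bounded and relatively closed because $r-r'\ge3\om/4$ on it. Let $\Gamma$ be the part where $t=0$ or $|\xi|=1/4$.

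At $(t_*,X_*,X_*')$ we have $\Psi\ge\bar f-2\eta/100$. Therefore $\sup_\Gamma\Psi\ge\bar f-3\eta/100$. Where $|\xi|=1/4$, we have $\Psi\le\bar f-\eta/16+\eta/100$, which is strictly smaller. So the supremum over $\Gamma$ comes from time $0$, where $\Psi\le\log N_\ka(0)+\eta/100$. It follows that $\log m\le\log N_\ka(0)+1/50+\eta$, and hence $m\le2N_\ka(0)$.
\end{proof}

A continuity argument removes the a priori bound on $m$.

\begin{prop}\label{prop:double}
Assume \emph{(F1)}. Let $L\ge1$, and let $\tau$ be given by Lemma \ref{lem:key} for $\bar m=3L$. If $\ka\ge0$ and $N_\ka(0)\le L$, then $N_\ka(t)\le2L$ for $t<\min(\tau,T_1)$.
\end{prop}

\begin{proof}
Suppose first that $\ka>0$. If $N_\ka(s)\le2L$, then Lemma \ref{lem:nojump}, applied to $u$ and $v$, gives
\[
u_t(\te)-v_t(\te')\le2L\big(\ell_\ka(\te-\te')+2\ep\big)+2\ep\qquad\text{for }0\le t-s<h .
\]
If $\ep\le\ka/6$, this means that $N_\ka\le3L$ on $[s,s+h)$. Starting from $s=0$, Lemma \ref{lem:key} improves the bound to $2L$ on $[0,h)$. We repeat with $s=h/2,h,3h/2,\dots$, always applying Lemma \ref{lem:key} from time $0$, until we reach $\min(\tau,T_1)$. Since $\tau$ does not depend on $\ka$, the case $\ka=0$ follows by letting $\ka\downarrow0$.
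\end{proof}

\subsection{Existence and uniqueness}
We are ready for the first main result.

\begin{thm}\label{thm:local}
Assume Hypotheses \ref{hyp:x} and \ref{hyp:coef} and condition \emph{(F1)}. Let $\alpha$ be bounded and Lipschitz.

\smallskip\noindent\emph{(i)}
There are $T^*\in(0,T]$ and a solution $u$ of \eqref{eq:main} on $[0,T^*)$ such that $\|u_t\|_{1,\infty}$ is bounded on compact subintervals. If $T^*<T$, then $\|u_t\|_{1,\infty}\to\infty$ as $t\uparrow T^*$. If $x$ is smooth, $u$ is a classical viscosity solution.

\smallskip\noindent\emph{(ii)}
Let $T_1<T^*$. Every subsolution $\underline u$ and every supersolution $\overline u$ on $[0,T_1)$ satisfy
\[
\sup(\underline u-u)_+\le C\sup(\underline u_0-\alpha)_+,\qquad \sup(u-\overline u)_+\le C\sup(\alpha-\overline u_0)_+,
\]
where $C$ depends on $\|\underline u\|_\infty$, $\|\overline u\|_\infty$ and $\sup_{t<T_1}\|u_t\|_{1,\infty}$. In particular, $u$ is the only solution.

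\smallskip\noindent\emph{(iii)}
Let $\bx^k\to\bx$, and let $\alpha^k\to\alpha$ uniformly with bounded Lipschitz constants. There is a $T_1>0$ such that the corresponding solutions satisfy $\sup_k\sup_{t<T_1}\|u^k_t\|_{1,\infty}<\infty$. For every such $T_1$, $u^k\to u$ locally uniformly on $[0,T_1)\times\R^n$.
\end{thm}

\begin{proof}
\emph{Comparison.}
Let $u$ be any bounded solution on $[0,T_1)$ with $\Lip(u_t)\le L$, where $L\ge1$. Fix $s$, and put $e=\sup(\underline u_s-u_s)_+$ and $\ka=e/L$. Then
\[
\underline u_s(\te)-u_s(\te')\le e+L|\te-\te'|\le2L\,\ell_\ka(\te-\te').
\]
Proposition \ref{prop:double} gives $\underline u_t-u_t\le4L\ka=4e$ for $0\le t-s<\tau$, with $\tau$ independent of $s$ and $e$. Finitely many iterations give the first estimate in (ii). The second is symmetric.

\smallskip
\noindent\emph{Short time existence for a smooth driver.}
Let $R=1+\|\alpha\|_{1,\infty}$. Apply Lemma \ref{lem:regular} at time $0$, with $f=r$, $Q=\R^n\times[-R-3,R+3]$ and $\eta=1/2$. Let $C$ bound $|\cF(\cdot,D\Theta,D^2\Theta)|$, and reduce $\tau$ so that $C\tau\le1$. The relations
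\[
\Theta_t(\te,\psi^\pm_t(\te))=\pm(R+1+Ct)
\]
define a classical supersolution $\psi^+$ and a classical subsolution $\psi^-$, with $R\le\pm\psi^\pm\le R+3$.

Let $u$ be the supremum of the classical viscosity subsolutions $w$ on $[0,\tau)$ such that $\psi^-\le w\le\psi^+$ and $w_0\le\alpha$. Denote its semicontinuous envelopes by $u^*$ and $u_*$. Lemma \ref{lem:nojump} applies uniformly to these $w$, so $u^*(0,\cdot)\le\alpha$. If $\phi\in C_b^\infty$ and $\phi\le\alpha$, then $\max(\psi^-,\phi-C't)$ is one of these $w$ for large $C'$. Hence $u_*(0,\cdot)\ge\alpha$.

By Perron's argument, $u^*$ is a classical viscosity subsolution and $u_*$ is a classical viscosity supersolution. This is \cite[Lemmas 4.2 and 4.4]{CIL}, whose proofs use only continuity and ellipticity of the operator. After reducing $\tau$, Proposition \ref{prop:double} with $\ka=0$ gives
\[
u^*(t,\te)-u_*(t,\te')\le2R|\te-\te'| .
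\]
So $u$ is a continuous solution with $\|u_t\|_{1,\infty}\le3R+3$. The time $\tau$ depends on $R$, and it depends on the driver only through a bound for its rough path norm.

\smallskip
\noindent\emph{Rough drivers.}
Approximate $\bx$ by lifts of smooth paths. The corresponding solutions exist on a common interval, where they are uniformly bounded and uniformly Lipschitz in space. By Lemma \ref{lem:nojump} they are equicontinuous in time. A subsequence converges locally uniformly, and its limit is a solution by Lemma \ref{lem:stab}.

By comparison, solutions constructed in this way on overlapping intervals agree, and we glue them into a maximal solution. The length of each interval depends only on a bound for the norm $\|\cdot\|_{1,\infty}$ of its initial condition, which proves the blow-up criterion. The same compactness argument, combined with uniqueness, proves (iii).
\end{proof}

\begin{rem}
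One cannot have $T^*=T$ in this generality. For $n=d=1$, $F=0$, $\si=rp$ and $x_t=t$, equation \eqref{eq:main} is the inviscid Burgers equation, whose gradient can blow up.
\end{rem}

\section{Equation with Hamiltonians of linear growth}\label{sec:global}

We now give conditions which exclude blow-up. Let $\cS^j$ be the class of smooth functions $\phi(\te,r,p)$ such that, for all multi-indices $a,b$,
\[
|\partial_{(\te,r)}^a\partial_p^b\phi|\le C_{a,b}\jp p^{\,j-|b|}.
\]

\begin{hyp}\label{hyp:global}
The $\si^l$ belong to $\cS^1$. Either they are all independent of $r$, or all the functions $\partial_r\si^l$ and $\si^l-p\cdot\partial_p\si^l$ belong to $\cS^0$. The drift satisfies \emph{(F2)}, and $|F|\le C_0(1+|r|)$ when $|p|,|M|\le1$.
\end{hyp}

For instance, with coefficients in $C_b^\infty$, one may take
\[
\si^l=a_l(\te)\jp p+A_l(\te)\cdot p+H_l\big(\te,r,p/\jp p\big).
\]
To go beyond Lipschitz data we shall add one of the following two conditions.
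\begin{itemize}
\item[\textbf{(A)}] $\si$ is independent of $r$, and $F-C_1r$ is nonincreasing in $r$ for some $C_1\ge0$.
\item[\textbf{(B)}] $\si^l=A_l(\te)\cdot p+H_l(\te,r)$ with $A_l,H_l\in C_b^\infty$, and $F$ satisfies (F3).
\end{itemize}

\begin{lem}\label{lem:uniform}
The time $\tau$ in Lemma \ref{lem:key} can be chosen independent of $\bar m$ in two cases: for $\ka=0$ under Hypothesis \ref{hyp:global}, and for all $\ka\ge0$ under \emph{(B)}.
\end{lem}

\begin{proof}
The bound $\mu\le\bar m$ was used only twice: to estimate the derivatives of \eqref{eq:K}, and at the end of Step 3. For the first purpose it is enough that the functions
\[
\mu^{-1}\partial_\te\si,\qquad\partial_r\si,\qquad\partial_p\si,\qquad p\cdot\partial_p\si-\si,
\]
evaluated at $(X,\mu\tilde p)$, be bounded with all their derivatives in $(X,\tilde p)$, uniformly in $\mu\ge1$. The last function is not needed when $\si$ is independent of $r$.

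If $\ka=0$, then $1/6\le|\tilde p|\le6$ by \eqref{eq:ptilde}. So $\jp{\mu\tilde p}$ is comparable to $\mu$, and the required bounds follow from Hypothesis \ref{hyp:global}. In Step 3, \eqref{eq:zeta}, \eqref{eq:qp} and $|\zeta_1|\ge3/4$ give $\mu/2\le\jp p\le3\mu$. The configuration found there is thus a $(4K,\jp p)$-configuration, and (F2) applies.

Under (B) the four functions are $DA^*\tilde p+\mu^{-1}\partial_\te H$, $\partial_rH$, $A$ and $-H$. They satisfy the required bounds for $|\tilde p|\le6$, and (F3) applies in Step 3.
\end{proof}

\begin{thm}\label{thm:global}
Assume Hypotheses \ref{hyp:x}, \ref{hyp:coef} and \ref{hyp:global}.

\smallskip\noindent\emph{(i)}
For bounded Lipschitz $\alpha$ we have $T^*=T$ in Theorem \ref{thm:local}, and for all $t<T$,
\[
\|u_t\|_\infty\le C(1+\|\alpha\|_\infty),\qquad\Lip(u_t)\le C'(1+\Lip(\alpha)),
\]
where $C'$ depends on $\|\alpha\|_\infty$. The convergence in Theorem \ref{thm:local}(iii) holds with $T_1=T$.

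\smallskip\noindent\emph{(ii)}
Assume in addition \emph{(A)} or \emph{(B)}. For every $\alpha\in\mathrm{BUC}(\R^n)$, equation \eqref{eq:main} has a unique solution $u$ on $[0,T)$, and $u$ is bounded and uniformly continuous. Sub- and supersolutions with $\underline u_0\le\alpha\le\overline u_0$ satisfy $\underline u\le u\le\overline u$. If $\bx^k\to\bx$ and $\alpha^k\to\alpha$ in $\mathrm{BUC}(\R^n)$, the solutions converge locally uniformly.
\end{thm}

\begin{proof}
(i) Fix $s<t_1<T^*$ and $\te_0\in\R^n$, and let $B=\sup_{s\le t<t_1}\|u_t\|_\infty$. Apply Lemma \ref{lem:regular} at time $s$ on $Q=\R^{n+1}$, with $f=r-\jp{\te-\te_0}/10$ and $\rho=\eta=1/10$. The time $\tau$ does not depend on $B$, because the bounds on $\si$ are uniform in $r$. The arguments $p,M$ of $F$ in $\cF(\cdot,D\Theta,D^2\Theta)$ have norm at most one. Hence $\cF\le2C_0(1+|r|)$.

Suppose that $t_1-s\le\tau$ and $4C_0\tau\le1$. Use \eqref{eq:mp} on the part of the hypograph where $s\le t<t_1$, $r\ge-B-1$ and $|\te-\te_0|\le R$. For large $R$ we have $\Theta\le0$ where $r=-B-1$ or $|\te-\te_0|=R$. Therefore
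\[
u_t(\te_0)\le\|u_s\|_\infty+\tfrac15+\tfrac12(2+B)\qquad\text{for }s\le t<t_1 .
\]
Together with the symmetric lower bound, this gives $B\le2\|u_s\|_\infty+3$. Iteration proves the first estimate on $[0,T^*)$.

Next apply Lemmas \ref{lem:key} and \ref{lem:uniform} with $v=u$ and $\ka=0$, on compact subintervals of $[0,T^*)$. They show that $\max(1,\Lip(u_t))$ at most doubles over a time which depends only on the bound for $\|u\|_\infty$. This proves the second estimate. Theorem \ref{thm:local} then gives $T^*=T$ and the convergence.

\smallskip
(ii) Let $\ep\in(0,1]$. Choose $\phi$ with $\|\phi-\alpha\|_\infty\le\ep$ and $\Lip(\phi)\le L$, where $1\le L<\infty$. Let $u^\pm$ be the solutions with data $\phi\pm2\ep$. We claim that
\begin{equation}\label{eq:gap}
u^+-u^-\le C\ep,
\end{equation}
with $C$ independent of $\ep$ and $L$.

Assume (A). For a smooth driver, $u^-+4\ep e^{C_1t}$ is a classical viscosity supersolution, so it lies above $u^+$. By (i), this inequality passes to rough drivers.

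Assume (B), and put $\ka=4\ep/L$. The pair $(u^+,u^-)$ has $N_\ka(0)\le2L$. By Proposition \ref{prop:double} and Lemma \ref{lem:uniform}, this bound at most doubles over a time independent of $L$ and $\ka$. Hence $u^+-u^-\le CL\ka=4C\ep$, and \eqref{eq:gap} is proved.

Every solution whose initial condition is within $\ep$ of $\alpha$ lies between $u^-$ and $u^+$. So the solutions issued from Lipschitz approximations of $\alpha$ converge uniformly. Their limit $u$ is uniformly continuous, and it is a solution by Lemma \ref{lem:stab}. We have $\underline u\le u^+\le u+C\ep$ and $\overline u\ge u^-\ge u-C\ep$, which proves comparison. Finally, for large $k$ the solution with data $(\alpha^k,\bx^k)$ lies between those with data $(\phi\pm2\ep,\bx^k)$. These converge to $u^\pm$ by (i), and \eqref{eq:gap} concludes the proof.
\end{proof}

\begin{rem}
We list some drifts covered by Theorem \ref{thm:global}.

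\smallskip\noindent(a)
A bounded Lipschitz $F(t,\te,p)$ satisfies (F3) with $\Lambda=\{1\}$. With $\si^l=-A_l(\te)\cdot p$, this is the setting of \cite[Theorem 4.7]{GTT}.

\smallskip\noindent(b)
Let $F(p)$ be Lipschitz. For almost every $p$,
\[
F(\la p)-\la F(p)=\la\int_1^\la\nu^{-2}\,(p\cdot DF-F)(\nu p)\,d\nu .
\]
So (F3) holds with $\Lambda=[1,2]$ if $p\cdot DF-F$ is bounded above, and with $\Lambda=[1/2,1]$ if it is bounded below. With $\si^l=H_l(r)$, this contains the setting of \cite[Theorem 5.5]{GTT}. Our use of the parameter $\la$ is modeled on this condition, which comes from \cite{LS00a}.

\smallskip\noindent(c)
Consider a continuous Isaacs operator
\[
F=\inf_i\sup_j\big\{\tr\big((A_{ij}A_{ij}^*)(t,\te)M\big)+b_{ij}(t,\te)\cdot p+c_{ij}(t,\te,r)\big\}.
\]
Suppose that $A_{ij}$, $b_{ij}$ and $c_{ij}(\cdot,\cdot,0)$ are uniformly bounded, and that all coefficients are uniformly Lipschitz in $(\te,r)$. By \eqref{eq:conf1} and \eqref{eq:trace}, $F$ satisfies (F3) for every choice of $\Lambda$.

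\smallskip\noindent(d)
The mean curvature operator for graphs, $F=\tr M-Mp\cdot p/\jp p^2$, satisfies (F2). Indeed $F=\tr(AA^*M)$, where $A(p)$ consists of the first $n$ rows of the orthogonal projection of $\R^{n+1}$ onto $(p,1)^\perp$. By \eqref{eq:conf1},
\[
|A(p)-A(p')|\le C\,|(p,1)-\la(p',1)|/\jp p\le CK\om/\jp p,
\]
and \eqref{eq:trace} applies. Taking $\si^l=a_l(\te)\jp p$, we obtain global well-posedness in $\mathrm{BUC}(\R^n)$ for graphs moving by mean curvature plus the rough normal forcing $a_l(\te)\,dx^l$.
\end{rem}

\begin{rem}
Our theorems do not cover the nonsmooth Hamiltonians $\si(Du)$ discussed in \cite{So}. For superlinear convex Hamiltonians and one signal, the results of \cite{FGLS,Se1} are global in time, whereas Theorem \ref{thm:local} is local.
\end{rem}

\section{Equation with H\"older initial condition}\label{sec:counter}

It remains to show that Theorem \ref{thm:global}(ii) is false without a condition such as (A) or (B). Take $n=d=1$, $T=1$ and $F=0$. Choose $\chi\in C_c^\infty((-1,1))$ with $\chi(r)=r$ on $[-1/2,1/2]$, and an odd $h\in C_c^\infty((-1/2,1/2))$ with $h=1$ on $[1/16,1/4]$. The equation
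\begin{equation}\label{eq:counter}
du=\chi(u)\,h(\partial_\te u)\,dx_t
\end{equation}
satisfies Hypothesis \ref{hyp:global}, and constants are solutions. Fix $\beta\in[1/2,1)$ and set
\[
\alpha(\te)=\min(|\te|^\beta,1).
\]
Then $\chi(\alpha)=0$ for $\te=0$ and for $|\te|\ge1$, while $h(\alpha')=0$ elsewhere. So $\alpha$ is a stationary classical viscosity solution for every smooth driver. By Lemma \ref{lem:stab}, it is a solution for every rough driver.

Let $u^k$ be the solution with the Lipschitz initial condition $\max(\alpha,2^{-k})$. By comparison, $\max(\alpha,2^{-k})\le u^k\le1$, and $m_k(t)=\inf_\te u^k_t(\te)$ is nondecreasing. The point of the construction is that an increment of $x$ of either sign raises $m_k$, up to an error which is small when $m_k$ is small.

\begin{lem}\label{lem:counter}
\emph{(i)} For all $k,t,\te,\te'$ we have $|u^k_t(\te)-u^k_t(\te')|\le2|\te-\te'|^\beta$.

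\smallskip\noindent\emph{(ii)}
There are $a_0,C>0$, depending only on $\beta$, with the following property. If $m_k(s)\le a_0$ and $|\delta x_{st'}|\le1/2$ for all $t'\in[s,t]$, then
\[
\log m_k(t)\ge\log m_k(s)+|\delta x_{st}|-C\,m_k(s)^{1/\beta-1}.
\]
\end{lem}

\begin{proof}
(i) By Theorem \ref{thm:global}(i) we may assume that $x$ is smooth. Then $w=(u^k)^{1/\beta}$ takes values in $[2^{-k/\beta},1]$, and it is a classical viscosity solution of
\[
\partial_tw=\beta^{-1}w^{1-\beta}\chi(w^\beta)\,h(\beta w^{\beta-1}\partial_\te w)\,\frac{dx}{dt}.
\]
The right side vanishes when $|\partial_\te w|\ge1$, and $w_0$ is $1$-Lipschitz. For $\ep\in(0,1)$, consider
\[
w_t(\te)-w_t(\te')-2|\te-\te'|-\ep\jp\te-\ep/(1-t).
\]
A positive supremum would be attained at a point with $t>0$ and $\te\ne\te'$. Both space derivatives of the test function have modulus greater than one there. The two viscosity inequalities and \eqref{eq:CI} would give $\ep/(1-t)^2\le0$, which is absurd. So $w_t$ is $2$-Lipschitz, and (i) follows.

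\smallskip
(ii) Put $a=m_k(s)$ and $\ell=(2a)^{1/\beta}$. Choose $a_0\le1/4$ so small that $\ell\le a/2$ whenever $a\le a_0$. Let $y$ be a smooth approximation of $x$ with $|\delta y_{st'}|\le3/5$ on $[s,t]$. Let $v$ be the solution driven by $y$ with $v_s=u^k_s$. Then $v\ge\alpha$, so $v\ge2a$ where $|\te|\ge\ell$.

Let $\varsigma\in\{-1,1\}$ satisfy $\varsigma\,\delta x_{st}=|\delta x_{st}|$, and define
\[
\psi_{t'}(\te)=e^{\varsigma\,\delta y_{st'}}\Big(a-\frac\ell2+\frac{\varsigma\te}{8}\Big),\qquad t'\in[s,t],\quad|\te|\le\ell .
\]
Since $e^{3/5}<2$, we have $0<\psi\le2a\le1/2$ and $\varsigma\,\partial_\te\psi\in[1/16,1/4]$. Thus $\chi(\psi)h(\partial_\te\psi)=\varsigma\psi$, and $\psi$ is a smooth solution of \eqref{eq:counter} with driver $y$. It lies below $v$ at time $s$ and at $|\te|=\ell$.

The classical comparison principle for Lipschitz Hamiltonians on a bounded interval gives $\psi\le v$. Hence $v_t\ge e^{\varsigma\,\delta y_{st}}(a-\ell)$ on all of $\R$. Letting $y\to x$, we obtain $m_k(t)\ge e^{|\delta x_{st}|}(a-\ell)$. The claim follows because $\log(1-\ell/a)\ge-2\ell/a$.
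\end{proof}

\begin{thm}\label{thm:nonunique}
Let $x$ be a scalar Brownian motion with its Stratonovich lift. Almost surely, for every $\beta\in[1/2,1)$, equation \eqref{eq:counter} has two distinct solutions with initial condition $\alpha=\min(|\cdot|^\beta,1)$. Both are bounded, uniformly continuous and $\beta$-H\"older in space. One is $\alpha$ itself, and the other satisfies $\inf_\te u_t(\te)>0$ for every $t>0$.
\end{thm}

\begin{proof}
Divide $I_j=[1/(j+1),1/j]$ into $j^4$ equal intervals, and let $V_j$ be the sum of the absolute increments of $x$ over them. The mean of $V_j$ is at least $j/2$, and its variance is at most $|I_j|$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely $V_j\ge2$ for all large $j$. Fix a H\"older continuous path with this property, and fix $\beta$.

Choose $j_0\ge2$ such that for all $j\ge j_0$ the oscillation of $x$ on $I_j$ is at most $1/2$, and
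\[
V_j\ge2,\qquad 2^{-j}\le a_0,\qquad Cj^4\,2^{-j(1/\beta-1)}\le1 .
\]
We claim that for $j\ge j_0$ and every $k$,
\begin{equation}\label{eq:climb}
m_k\big(1/(j+1)\big)\ge2^{-j-1}\quad\Longrightarrow\quad m_k(1/j)\ge2^{-j}.
\end{equation}
Otherwise $m_k$ would stay in $[2^{-j-1},2^{-j}]$ on $I_j$. Summing the inequality of Lemma \ref{lem:counter}(ii) over the $j^4$ subintervals would then give $\log2\ge V_j-1\ge1$, which is false.

Since $m_k(1/k)\ge2^{-k}$, \eqref{eq:climb} yields $m_k(1/j)\ge2^{-j}$ for $j_0\le j\le k$. By Lemma \ref{lem:counter}(i) and Lemma \ref{lem:nojump}, the $u^k$ are uniformly equicontinuous. A subsequence converges locally uniformly to a function $u$, which by Lemma \ref{lem:stab} is a solution with $u_0=\alpha$. It satisfies $u_t\ge2^{-j}$ whenever $j\ge j_0$ and $t\ge1/j$. Since $\alpha(0)=0$, it differs from the stationary solution.
\end{proof}

\begin{rem}
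By Proposition \ref{prop:equiv}, both solutions are controlled viscosity solutions in the sense of \cite{GTT}. Both are also locally uniform limits of classical viscosity solutions whose drivers converge to $\bx$ and whose initial conditions converge uniformly to $\alpha$. So the classical solution map of \eqref{eq:counter} has no jointly continuous extension to bounded uniformly continuous data and Brownian drivers.
\end{rem}

\end{document}
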